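\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\ff}{\mathbf f}
\newcommand{\mm}{\mathsf m}
\newcommand{\rr}{\mathrm r}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ol}{\overline}
\newcommand{\bs}{\backslash}
\newcommand{\sig}[1]{{}^\sigma\!#1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
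\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diag}{diag}

\title[The twisted GGP conjecture]{The twisted Gan--Gross--Prasad conjecture for $\U(V)\subseteq\GL(V)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11F67, 11F70; Secondary 22E55}

\begin{document}

\begin{abstract}
We prove the global twisted Gan--Gross--Prasad conjecture for $\U(V)\subseteq\GL(V)$ for all quadratic extensions of number fields and all cuspidal representations. We also prove its Ichino--Ikeda refinement for all tempered cuspidal representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The conjectures of Gan, Gross, and Prasad \cite{GGP12} describe the vanishing of certain automorphic periods in terms of central $L$-values. For unitary groups they have been established by relative trace formulas. See \cite{Zha14,BPLZZ,BPCZ} for Hermitian spaces and \cite{Liu,Xue16,BLX} for skew-Hermitian spaces.

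A twisted form of the skew-Hermitian conjecture, depending on two quadratic extensions $E$ and $K$ of a number field $F$, was proposed in \cite{GGP23}. For $K=E$ it concerns the subgroup $\U(V)$ of $\GL(V)$. Wang \cite{Wan} introduced a pair of relative trace formulas for this case. She proved the conjecture when $E/F$ is everywhere unramified and split at the archimedean and dyadic places, all data are unramified at the inert places, and the representation is supercuspidal at two split places. Under the same hypotheses she deduced the refined conjecture from a conjectural unramified computation. Lu, Wang, and Zhang \cite{LWZ} extended the method to other $K$, under hypotheses of the same kind. Locally, principal series and Steinberg representations were treated in \cite{GGP23}, and tempered representations of $p$-adic groups by Le \cite{Le}.

Here we prove the global conjecture for $K=E$, and its refinement, with none of these hypotheses. We do not treat $K\ne E$, nor the formula for $V$ in terms of local root numbers.

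\subsection{Main result}
Let $\sigma\colon x\mapsto\bar x$ generate $\mathrm{Gal}(E/F)$, and let $\eta$ be the quadratic character of $\A_F^\times$ attached to $E$. Fix a Hecke character $\mu$ of $E$ extending $\eta$ and a nontrivial character $\psi$ of $\A_F/F$. An $n$-dimensional skew-Hermitian space $V$ over $E$ then has a Weil representation $\omega_V$ of $\U(V)(\A_F)$, with theta series $\Theta(h,\phi)$. For a cuspidal automorphic representation $\pi$ of $\GL_n(\A_E)$, put
\[
\cP_V(\varphi,\phi)=\int_{\U(V)(F)\bs\U(V)(\A_F)}\varphi(h)\ol{\Theta(h,\phi)}\,dh,\qquad \varphi\in\pi,\ \phi\in\omega_V .
\]
All global $L$-functions include their archimedean factors. Our main theorem is \cite[Conjecture~2.2]{GGP23}.

\begin{theorem}\label{thm:main}
Let $E/F$ be any quadratic extension of number fields and $\pi$ any cuspidal automorphic representation of $\GL_n(\A_E)$. Then $\cP_V\neq0$ if and only if
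\begin{enumerate}
\item $\Hom_{\U(V)(F_v)}(\pi_v\otimes\ol{\omega_{V,v}},\C)\ne0$ for every place $v$ of $F$, and
\item $L(\frac12,\pi\times\sig{\pi^\vee}\otimes\mu^{-1})\ne0$.
\end{enumerate}
If {\rm(2)} holds, then $\cP_V\ne0$ for exactly one $V$ up to isomorphism.
\end{theorem}

The proof includes the following local result. Its $p$-adic tempered case is due to Le \cite{Le}. Our argument does not use his.

\begin{theorem}\label{thm:local}
Let $v$ be a place of $F$ that does not split in $E$, possibly archimedean. For every irreducible admissible representation $\pi_v$ of $\GL_n(E_v)$,
\[
\sum_V\dim\Hom_{\U(V)}(\pi_v\otimes\ol{\omega_V},\C)\le1,
\]
where $V$ runs over the $n$-dimensional skew-Hermitian spaces over $E_v$. Equality holds if $\pi_v$ is tempered.
\end{theorem}

At split places there is only one $V$, and the bound is a theorem of Sun and Sun--Zhu \cite{Sun,SZ}.

\subsection{Refined twisted GGP conjecture}
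Suppose that $\pi$ is tempered. Use Tamagawa measures, and let $\langle\,,\rangle$ be the Petersson product on $\GL_n(E)\bs\GL_n(\A_E)^1$. Factor this product, the inner product of $\omega_V$, and $dh$ over the places of $F$, with hyperspecial subgroups of volume one almost everywhere. Put
\begin{gather*}
\alpha_v(\varphi_v,\phi_v)=\int_{\U(V)(F_v)}\langle\pi_v(h)\varphi_v,\varphi_v\rangle\,\ol{\langle\omega_{V,v}(h)\phi_v,\phi_v\rangle}\,dh_v,\\
\cL(s,\pi)=\prod_{i=1}^n\frac{\zeta_E(s+i-\frac12)}{L(s+i-\frac12,\eta^i)}\cdot\frac{L(s,\pi\times\sig{\pi^\vee}\otimes\mu^{-1})}{L(s+\frac12,\pi\times\pi^\vee)},
\end{gather*}
and $\alpha_v^\natural=\alpha_v/\cL(\frac12,\pi_v)$. We also write $\alpha_v$ for the associated Hermitian form.

\begin{theorem}\label{thm:refined}
\begin{enumerate}
\item Let $v$ be an odd finite place at which $E$, $\psi$, $\mu$ are unramified and $V$ has a self-dual lattice. For every unramified tempered $\pi_v$, the spherical unit vectors satisfy
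\[\alpha_v^\natural(\varphi_v,\phi_v)=\Vol(\U(V)(\cO_{F_v})).\]
\item For every tempered cuspidal $\pi$, every $V$, and all factorizable $\varphi$ and $\phi$,
\[
|\cP_V(\varphi,\phi)|^2=\cL(\tfrac12,\pi)\prod_v\alpha_v^\natural(\varphi_v,\phi_v).
\]
\end{enumerate}
\end{theorem}

Part (1) is, at odd places, the computation assumed in \cite{Wan}. Part (2) is \cite[Conjecture~2.7]{GGP23}.

\subsection{Outline of proof}
We use the trace formulas of \cite{Wan}. Their orbital integrals depend on a choice of normal representatives, and this was the obstacle to transfer at ramified places. We first show that the \emph{matching} of orbital integrals does not depend on the choice (Proposition~\ref{prop:indep}). This is a local Siegel--Weil identity in rank one, close to the compatibility of Jacquet--Rallis transfer with the Weil representation exploited in \cite{BPfl}. Representatives can then be chosen separately at each place. Where they vary analytically, both trace formulas descend to the Jacquet--Rallis Lie algebras.

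This gives transfer on an open set only. We show that the set detects every local distribution we need, including those of nontempered representations whose local $L$-factor has a pole at $\frac12$. The same problem at an auxiliary split place is solved with Iwahori--Hecke operators, in the spirit of Flicker's regular functions \cite{Fli}.

A global argument, of the kind used by Clozel \cite{Clo} for base change, shows that spectral multipliers preserve matching. This has two consequences. The isolation theorem of \cite{BPLZZ} applies, so no supercuspidal component is needed. Also, one identity of Plancherel integrals can be disintegrated into an identity of local distributions, an idea we take from Beuzart-Plessis \cite{BPpl}. Theorem~\ref{thm:local} combines the Mackey theory of \cite{GGP23} with a Gelfand--Kazhdan argument for supercuspidal representations.

\subsection{Notation and measures}
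From now on we replace $(\psi,\mu)$ by $(\psi^{-1},\mu^{-1})$. The complex conjugates then disappear from $\cP_V$, $\alpha_v$ and the $\Hom$ spaces, and the relevant $L$-function becomes
\[L(s)=L(s,\pi\times\sig{\pi^\vee}\otimes\mu).\]
After a twist, $\pi$ is unitary. Fix $j\in E^\times$ with $\bar j=-j$, and put $\psi_E=\psi\circ\frac12\Tr$.

Let $G=\Res_{E/F}\GL_n$, with center $Z$, and let $H=\U(V)$. A basis of $V$ identifies $\GL(V)$ with $G$. We write $E_n$ for row vectors, $E^n$ for column vectors, and $[G]=G(F)\bs G(\A_F)$. Characters and absolute values are evaluated on matrices through the determinant. In local statements we drop $v$, write $G$ and $H$ for the groups of points, and allow $E=F\times F$. At archimedean places representations are Casselman--Wallach, tensor products are completed, and functionals are continuous. The symbol $\cS$ denotes Schwartz functions.

Local vector spaces carry self-dual measures, $\GL_n$ carries $|g|^{-n}\prod dg_{ik}$, and $H$ carries the measure attached to the self-dual measure for $\psi(\tr XY)$ on its Lie algebra. In global arguments we use these measures on a large finite set $S$ of places, and give hyperspecial subgroups volume one outside $S$. We write $\doteq$ for equality up to a factor $|a|_v^{1/2}$, where $a$ is a product of powers of $2$ and $j^2$ with exponents depending only on $n$. Such factors have product one over all $v$.

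\section{Relative trace formula on the general linear group}
\subsection{Orbital integrals on the general linear group}
Let $p\in F[t]$ be monic and separable of degree $n$, with $p(0)\neq0$. Put $L=F[t]/(p)$, let $\delta\in L$ be the class of $t$, and put
\[
L_E=L\otimes_FE,\qquad T=L^\times,\qquad T^1=\{u\in L_E:u\bar u=1\}.
\]
The basis $1,\delta,\dots,\delta^{n-1}$ identifies $L$ with $F_n$ and embeds $L_E^\times$ in $G$. Let $\rr(x)$ be the coefficient of $\delta^{n-1}$ in $x$. The unimodular pairing $\rr(xy)$ identifies $L$ with $F^n$ as well.

A \emph{representative} of $p$ is an element $c\in L_E$ with $c\bar c=\delta$. For $\gamma\in G$ let $p_\gamma\in F[t]$ be the characteristic polynomial of $\gamma\bar\gamma$, and call $\gamma$ regular semisimple if $p_\gamma$ is separable. By \cite[Chapter~1, Lemma~1.1]{AC}, there is a $\gamma$ with $p_\gamma=p$ exactly when $p$ has a representative $c$. These $\gamma$ then form the single class $\{g^{-1}c\bar g\}$, and $c$ has stabilizer $T$. All this holds locally and globally.

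Now work locally. Put $(R(g)\Phi)(z)=\mu(g)|g|_E^{1/2}\Phi(zg)$ for $\Phi\in\cS(E_n)$. The space of test functions is $\cT'=\cS(G,\cS(E_n))$, with the action
\[(g\ff')(\gamma)=R(g)\,\ff'(g^{-1}\gamma\bar g).\]
For $x\in F_n$ and $y\in F^n$ let $\Phi^\dagger(x,y)=\int_{F_n}\Phi(x+jw)\psi(wy)\,dw$. Then $(R(h)\Phi)^\dagger(x,y)=\eta(h)\Phi^\dagger(xh,h^{-1}y)$ for $h\in\GL_n(F)$.

\begin{definition}
For a representative $c$ and $q\in L^\times$, put $O'(c,q;\ff')=\int_G((g\ff')(c))^\dagger(1,q)\,dg$.
\end{definition}

The class of $c$ is closed. So for a suitable cutoff $\beta$ with $\int_T\beta(tg)\,d^\times t=1$, the integral $\Phi_c=\int_G\beta(g)(g\ff')(c)\,dg$ converges in $\cS(L_E)$, and
\begin{equation}\label{eq:Phic}
O'(c,q)=\int_T\Phi_c^\dagger(t,q/t)\eta(t)\,d^\times t .
\end{equation}
Thus $O'$ converges absolutely. It is continuous in $(p,c,q)$ and integrable in $q$. For $e\in L_E^\times$ we have
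\begin{equation}\label{eq:change}
(g\ff')(ce/\bar e)=R(e)\,(e^{-1}g\ff')(c).
\end{equation}

\begin{definition}
At a nonarchimedean split place, call $c$ \emph{adapted} to $\ff'$ if $((g\ff')(c))^\dagger$ is supported in $L^\times\times L^\times$ for all $g\in G$. Call $\ff'$ \emph{regular} if it is supported on regular semisimple elements and every $p$ has an adapted representative.
\end{definition}

\begin{lemma}\label{lem:regular}
Let $\ff'$ be regular.
\begin{enumerate}
\item The adapted representatives of a given $p$ form an open set.
\item Let $W\subseteq E_n$ be an $E$-submodule stable under $z\mapsto\ol{z\gamma}$. If $W\ne E_n$, then $\ff'(\gamma)$ vanishes on $W$. If $W\ne0$, its integral over every coset of $W$ vanishes.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions $(g\ff')(c)$ lie in finitely many $T$-orbits. They are therefore all fixed by $R(e)$ for $e\in L_E^\times$ near $1$, and (1) follows from \eqref{eq:change}.

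For (2) we may assume that $\gamma=c$ is adapted. Then $W$ is stable under $\delta$, so it is an ideal of $L_E$. It is therefore stable under conjugation, and $W=W_0\otimes E$ for an ideal $W_0$ of $L$. Put $\Phi=\ff'(c)$. The restriction of $\Phi$ to $W$ involves only the values $\Phi^\dagger(x,y)$ with $x\in W_0$. Its integrals along $W$ involve only those with $yW_0=0$. In the respective cases $x$ or $y$ is not a unit.
\end{proof}

\subsection{Global distribution on the general linear group}
Global test functions are restricted tensor products, equal to $1_{G(\cO_{F_v})}\otimes1_{\cO_{E_v,n}}$ almost everywhere. They need not factor over a given finite set of places. Put
\[
I(\ff')=\int_{[G]}\sum_{\gamma\in G(F)}\sum_{z\in E_n}(g\ff')(\gamma)(z)\,dg,
\]
and let $I_p$ be the part with $p_\gamma=p$. For $a\in Z(\A_F)$ write $\ff'^a(\gamma)=\ff'(a\gamma)$.

\begin{proposition}\label{prop:geoGL}
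Suppose that $\ff'$ is regular at a place $v_0$. Then $\int_{[G]}\sum_\gamma|\sum_z(g\ff'^a)(\gamma)(z)|\,dg$ is finite, and is integrable over $a\in[Z]$. If $p$ has a representative, it has one that is adapted at $v_0$. For any such $c$,
\[I_p(\ff')=\sum_{q\in L^\times}O'(c,q;\ff'),\]
and the sum converges absolutely.
\end{proposition}
\begin{proof}
By reduction theory we may take $g=bg_0$, with $g_0$ in a compact set and $b=\diag(b_1,\dots,b_n)$ positive real with $b_i\gg b_{i+1}$. Let $r=\max(b_1,b_n^{-1})$ be large. Call a set of terms negligible if its total is $O(r^{-N})$ for all $N$.

Suppose that $r=b_1$. There is a $k$ such that $b_k\gg r^{1/n}$ and either $k=n$ or $b_k/b_{k+1}\ge r^{1/n}$. Let $W=\{z_1=\dots=z_k=0\}$. The terms with $z\notin W$ or $W\gamma\ne W$ are negligible, since in each of them a nonzero coordinate with bounded denominator is multiplied by $\gg r^{1/n}$. The other terms vanish by Lemma~\ref{lem:regular}(2). If $r=b_n^{-1}$, apply Poisson summation in $z$ and argue symmetrically, using the second assertion of that lemma. These bounds involve only seminorms of the restriction of $\ff'^a$ to $G(\A_F)^1$, so they are integrable in $a$.

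The torus $T^1$ is a rational variety and so satisfies weak approximation. Lemma~\ref{lem:regular}(1) therefore gives an adapted global $c$. Unfolding and Poisson summation give
\[
I_p=\int_{T(F)\bs G(\A_F)}\sum_{x,y\in L^\times}((g\ff')(c))^\dagger(x,y)\,dg .
\]
This converges absolutely, because the class of $c$ is closed and $\int_{\A_L^\times}\sum_{q\in L^\times}|\Phi^\dagger(t,q/t)|\,d^\times t$ is bounded by a seminorm of $\Phi$. The group $T(F)$ acts freely on the pairs $(x,y)$, with invariant $q=xy$.
\end{proof}

\section{Relative trace formula on the unitary group}
\subsection{Orbital integrals on the unitary group}
Work locally. Let $\rho$ be the Heisenberg representation of $V$, with
\[\rho(z)\rho(w)=\psi(\tfrac12\Tr\langle z,w\rangle)\rho(z+w),\]
and let $\iota$ be the parity operator. View $\Omega=\omega_V\otimes\ol{\omega_V}$ as a space of operators. The Wigner transform
\[A^\ddagger(z)=\tr(\rho(z)\iota A)\]
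is an isometric isomorphism $\Omega\to\cS(V)$. It carries conjugation by $\omega_V(h)$ to the linear action of $h$. Let $X\in\mathfrak u(V)$ be such that $1+X$ is invertible, and put $u=(1+X)(1-X)^{-1}$. Then
\begin{equation}\label{eq:weyl}
\tr(\omega_V(u)A)=|2|^{-n}\mu(1+X)|1+X|_E^{1/2}\int_VA^\ddagger(z)\psi(\tfrac12\langle Xz,z\rangle)\,dz.
\end{equation}
This is the usual formula for the Weyl symbol. It follows from the Schr\"odinger model of $\U(V\oplus-V)$ \cite[\S\S1--2]{HKS}, since relative to the diagonal and antidiagonal Lagrangians
\[
(u,1)=\begin{pmatrix}1&X\\0&1\end{pmatrix}\begin{pmatrix}1+X&0\\0&(1-X)^{-1}\end{pmatrix}\begin{pmatrix}1&0\\X&1\end{pmatrix}.
\]

The space of test functions is $\cT^V=\cS(G,\Omega)$, with the action of $H\times H$ given by
\[((h_1,h_2)\ff)(\zeta)=\omega_V(h_1)\,\ff(h_1^{-1}\zeta h_2)\,\omega_V(h_2)^{-1}.\]
Let $p_\zeta$ be the characteristic polynomial of $\zeta\zeta^*$, where $*$ is the adjoint. For $q\in L^\times$, let $V_q$ be $L_E$ with the form $\langle z,w\rangle=-2j^{-1}\rr(qz\bar w)$. Every pair consisting of a space $V$ and a self-adjoint operator with characteristic polynomial $p$ is isomorphic to $(V_q,\delta)$, for a $q$ that is unique modulo norms from $L_E^\times$. Suppose that $p$ has a representative $c$. Then, as $V$ varies, the double cosets with $p_\zeta=p$ are those of $c\in\GL(V_q)$, with $q$ taken modulo norms. The stabilizer of $c$ is the diagonal $T^1$.

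\begin{definition}
For a family $\ff=(\ff^V)_V$ indexed by isometry classes, put
\[O(c,q;\ff)=\int_{\U(V_q)^2}\big(((h_1,h_2)\ff^{V_q})(c)\big)^\ddagger(1)\,dh_1\,dh_2 .\]
\end{definition}

As in \eqref{eq:Phic}, a cutoff gives an operator $A_{c,q}\in\Omega$ such that
\begin{equation}\label{eq:Ac}
O(c,qz\bar z)=\int_{T^1}A_{c,q}^\ddagger(uz)\,du\qquad(z\in L_E^\times).
\end{equation}
For $u\in T^1$ we may take $A_{cu,q}=\omega_{V_q}(u)A_{c,q}$.

\begin{lemma}\label{lem:nonnorm}
Let $\zeta\colon V'\to V$ be a linear isomorphism with $p_\zeta$ separable. If $V'\not\simeq V$, then $p_\zeta$ has no representative. Whenever it has none, the stabilizer $T^1$ of $\zeta$ in $\U(V)\times\U(V')$ contains a compact subgroup with no nonzero invariants in $\omega_V\otimes\ol{\omega_{V'}}$.
\end{lemma}
\begin{proof}
A representative $c$ would give the isometry $c^{-1}\zeta$. Suppose there is none, so that $\delta$ is not a norm in some factor $L_i$ of $L$. As modules for $T^1$, the two spaces are $V_q$ and $V_{q/\delta}$. Their $L_i$-components are the two inequivalent skew-Hermitian lines over $L_i\otimes E$. By the dichotomy for $\U(1)$ (see \cite{HKS}), every character of the compact group $T_i^1$ occurs exactly once in the sum of the two Weil representations. So they have no character in common.
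\end{proof}

Suppose that $E=F\times F$. Then $H=\GL_n(F)$ acts on $\omega_V=\cS(F_n)$ by $\mu(h,1)|h|^{1/2}\phi(xh)$, and $\Omega=\cS(E_n)$. The rule
\begin{equation}\label{eq:split}
\ff(\gamma_1,{}^t\gamma_2)=\ff'(\gamma_1,\gamma_2)
\end{equation}
is an isomorphism $\cT'\to\cT^V$. It identifies the action of $G$ with that of $H\times H$, and it identifies $\dagger$ with $\ddagger$ up to a rescaling of coordinates. We call $\ff$ regular if $\ff'$ is.

Let $\Xi$ be the Harish-Chandra function of $G$. Whether or not $E$ is split,
\begin{equation}\label{eq:Xi}
\int_H\Xi(h)\,|\langle\omega_V(h)\phi,\phi'\rangle|\,dh<\infty,\qquad \int_G|f(g)|\,\Xi(xgy)\,dg\ll\Xi(x)\Xi(y)
\end{equation}
for $f\in\cS(G)$. The first bound is proved in \cite[\S6]{Wan}. The second follows from $\int_K\Xi(xky)\,dk=\Xi(x)\Xi(y)$. For split $E$ and tempered $\pi$, \cite[Proposition~6.2.2]{Xue16} states that
\begin{equation}\label{eq:RS}
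\alpha=\lambda\otimes\bar\lambda
\end{equation}
up to a constant depending only on the measures, where $\lambda$ is the Rankin--Selberg integral at $\frac12$. In particular $\alpha\ne0$.

\begin{lemma}\label{lem:vanish}
Let $F$ be nonarchimedean and $\pi$ unitary supercuspidal. Let $M_V$ be the quotient of $\pi\otimes\omega_V$ by the kernel of $\alpha$. For $\ff\in\cS(G,\omega_V\otimes\ol{\omega_{V'}})$, let $[\ff]$ be the image of $\pi(\ff)=\int\pi(g)\otimes\ff(g)\,dg$ in $M_V\otimes\ol{M_{V'}}$. Suppose that $V\not\simeq V'$, or that $V=V'$ and all orbital integrals of $\ff$ vanish. Then $[\ff]=0$.
\end{lemma}
\begin{proof}
The pairing of $[\ff]$ with a pure tensor has the form
\[
\int_G\langle\pi(g)v',v\rangle\int_{\U(V)\times\U(V')}\langle((h,h')\ff)(g),A\rangle\,dh\,dh'\,dg,
\]
which converges absolutely by \eqref{eq:Xi}. It suffices to show that the inner integral vanishes when $p_g$ is separable. If $p_g$ has no representative, this follows from Lemma~\ref{lem:nonnorm}. Otherwise we may assume that $V=V_q$ and $g=c$. The inner integral is then $\int_VO(c,qz\bar z)\ol{A^\ddagger(z)}\,dz=0$.
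\end{proof}

\subsection{Global distribution on the unitary group}
Globally, let $\vartheta$ be the functional on $\Omega$ with $\vartheta(\phi_1\otimes\bar\phi_2)=\Theta(1,\phi_1)\ol{\Theta(1,\phi_2)}$. By Poisson summation, $\vartheta(A)=\sum_{z\in V}A^\ddagger(z)$. For a family $\ff=(\ff^V)$ with finitely many nonzero members, put
\[
J(\ff)=\sum_V\int_{[H]^2}\sum_{\zeta\in G(F)}\vartheta\big(((h_1,h_2)\ff^V)(\zeta)\big)\,dh_1\,dh_2,
\]
and let $J_p$ be the part with $p_\zeta=p$.

\begin{proposition}\label{prop:geoU}
Suppose that $\ff$ is regular at $v_0$. Then the integral and the sum over $\zeta$ converge absolutely, also after integrating the translates $\ff^a$ over $[Z]$. If $p$ has no representative, then $J_p=0$. If $c$ is a representative adapted at $v_0$, then $J_p(\ff)=\sum_{q\in L^\times}O(c,q;\ff)$, and the sum converges absolutely.
\end{proposition}
\begin{proof}
Up to bounded factors, $h_1$ and $h_2$ are elements $a$ and $b$ of the positive chamber of a maximal $F$-split torus. By symmetry, assume that the largest entry $r$ of $a$ is at least that of $b$. Fix $\epsilon>0$ small in terms of $n$. The terms for which $a^{-1}\zeta b$ or its inverse has an entry larger than $r^\epsilon$ are negligible. If any term remains, then corresponding entries of $a$ and $b$ agree up to a factor $O(r^\epsilon)$, because $\zeta$ is invertible.

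There is a standard isotropic subspace $X\neq0$ across which the entries of $a$ drop by a factor $\gg r^{1/n}$. The remaining $\zeta$ preserve $X$ and $X^\perp$. Write both theta series in the mixed model $\cS(X^*,\omega_{X^\perp/X})$. Only the terms at the origin of $X^*$ are not negligible. At $v_0$, write $X=X^+\oplus X^-$ with $X^+\subseteq F_{v_0}^n$. Evaluation at the origin factors through restriction to the annihilator $W_1\subsetneq F_{v_0,n}$ of $X^+$. If $\zeta=(\gamma_1,{}^t\gamma_2)$, then $\gamma_1$ and $\gamma_2$ both preserve $W_1$. So these terms vanish, by Lemma~\ref{lem:regular}(2) with $W=W_1\times W_1$. The center is handled as before.

If $p$ has no representative, then by the Hasse norm theorem it has none at some place $v$. Unfold each double coset to an integral over $T^1(F)\bs H(\A_F)^2$. Averaging over the compact subgroup given by Lemma~\ref{lem:nonnorm} at $v$ shows that it vanishes. If $c$ is adapted, unfolding gives a sum over $q$ modulo norms and $z\in L_E^\times/T^1(F)$. This is a sum over $qz\bar z\in L^\times$, and it converges as in Proposition~\ref{prop:geoGL}.
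\end{proof}

\section{Fundamental lemma and smooth transfer}
This section is local.

\subsection{Matching of test functions}
\begin{definition}
We say that $\ff'$ and $\ff=(\ff^V)$ \emph{match} if $O'(c,q;\ff')=O(c,q;\ff)$ for all $p$, $c$ and $q$. The same definition applies over a finite product of completions of $F$.
\end{definition}

\begin{proposition}\label{prop:indep}
Fix $p$. The following are equivalent.
\begin{enumerate}
\item For one representative $c$, we have $O'(c,q)=O(c,q)$ for all $q$.
\item The same holds for every representative.
\item For every representative $c$, we have $\int_LO'(c,q)\,dq=\int_LO(c,q)\,dq$.
\end{enumerate}
\end{proposition}
\begin{proof}
Denote the integrals in (3) by $\mathcal Z'(c)$ and $\mathcal Z(c)$. Let $x\in L$ be such that $e=1+jx$ is invertible. By \eqref{eq:Phic}, $\mathcal Z'(c)=\int_L\Phi_c(t)\eta(t)\,dt$. By \eqref{eq:change} and Fourier inversion,
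\begin{align*}
\mathcal Z'(ce/\bar e)&=\mu(e)|e|_E^{1/2}\int_L\Phi_c(t+jtx)\eta(t)\,dt\\
&=\mu(e)|e|_E^{1/2}\int_LO'(c,q)\psi(-\rr(xq))\,dq .
\end{align*}
By \eqref{eq:Ac} and the case $X=0$ of \eqref{eq:weyl}, $\mathcal Z(c)=\sum_{q_0}C_{q_0}\tr A_{c,q_0}$. Here $q_0$ runs over $L^\times$ modulo norms, and the constants $C_{q_0}$ depend only on measures. Now apply \eqref{eq:weyl} with $X=jx$. Then $u=e/\bar e$, and $\frac12\langle Xz,z\rangle=-\rr(xq_0z\bar z)$. We obtain
\[
\mathcal Z(ce/\bar e)=\sum_{q_0}C_{q_0}\tr\big(\omega_{V_{q_0}}(u)A_{c,q_0}\big)=\mu(e)|e|_E^{1/2}\int_LO(c,q)\psi(-\rr(xq))\,dq .
\]
The elements $ce/\bar e$ are dense in the set $cT^1$ of all representatives, and $\mathcal Z$ and $\mathcal Z'$ are continuous on this set. Since the Fourier transform is injective, equality of the orbital integrals at any one $c$ is equivalent to (3).
\end{proof}

Matching is preserved when both functions are multiplied by a compactly supported smooth function of $p$. It is also preserved by translation by $a\in Z$. Indeed, this replaces $c$ by $ac$ and $\delta$ by $a\bar a\delta$, and $\eta$ is trivial on the resulting change of basis of $L$.

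At a split place, $\mathcal Z$ and $\mathcal Z'$ are the same integral under \eqref{eq:split}, up to a positive constant. So after multiplication by a positive constant, which is $1$ for unramified data, \eqref{eq:split} produces matching functions (compare \cite[\S4]{Wan}). We call these \emph{split pairs}. Split pairs are stable under the Bernstein center.

\subsection{Smooth transfer}
Regard $V$ as a Hermitian space by multiplying its form by $-j/2$, and let $\mathfrak h(V)$ be the space of self-adjoint operators. Functions $\varphi'\in\cS(\gl_n(F)\times F_n\times F^n)$ and $\varphi^V\in\cS(\mathfrak h(V)\times V)$ \emph{match in the sense of Jacquet--Rallis} if
\begin{equation}\label{eq:JR}
\int_{\GL_n(F)}\varphi'(h^{-1}\delta h,1\cdot h,h^{-1}q)\eta(h)\,dh=\int_{\U(V_q)}\varphi^{V_q}(h^{-1}\delta h,h^{-1}\cdot1)\,dh
\end{equation}
for all $p$ and $q$. No transfer factor appears, because the usual one, $\eta(\det(x,xX,\dots,xX^{n-1}))$, equals $1$ at $(\delta,1,q)$. We use three known results.

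\begin{theorem}\label{thm:JR}
\begin{enumerate}
\item {\rm\cite{Zha14,Xue19}} On each side, the functions that have a match are dense. If $F$ is nonarchimedean, all functions have one.
\item {\rm\cite{Zha14,Xue19,Cha}} If $\varphi'$ matches $(\varphi^V)$, then $\widehat\varphi'$ matches $(\epsilon_V\widehat\varphi^V)$. Here the Fourier transform is taken in the matrix variable. The constant $\epsilon_V$ is a product of powers of $\epsilon(\frac12,\eta,\psi)$, $\eta(-1)$, $\eta(2)$ and $\eta(\det V)$, with exponents depending only on $n$.
\item {\rm\cite{Yun,BPfl}} Let $E/F$ be an unramified field extension, and give hyperspecial subgroups volume one. The characteristic function of the integral points on the linear side matches the analogous function for the space $V^+$ with a self-dual lattice, together with zero for the other space.
\end{enumerate}
\end{theorem}

Let $U$ be an open set of monic polynomials with nonzero constant term, not necessarily separable. A \emph{section} over $U$ is an analytic family $c_p\in E[t]/(p)$ with $c_p\bar c_p=t$. At archimedean places we take $U$ and the family to be Nash. Every representative of a separable $p$ extends to a section near $p$, because the norm map is submersive. Near $(t-1)^n$ there is the section $\sqrt t$. If $X$ has characteristic polynomial $p\in U$, write $c(X)=c_p(X)$. A subscript $U$ denotes the open subset on which the relevant characteristic polynomial lies in $U$.

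If $\gamma\in G_U$, then $s=c(\gamma\bar\gamma)^{-1}\gamma$ satisfies $s\bar s=1$. By Hilbert's Theorem 90, $\gamma=g^{-1}c(X)\bar g$ with $X\in\gl_n(F)_U$, and the pair $(g,X)$ is unique up to $\GL_n(F)$. On the unitary side, $c(\zeta\zeta^*)^{-1}\zeta\in H$. We obtain isomorphisms of manifolds
\begin{equation}\label{eq:polar}
G_U\simeq \GL_n(F)\bs(G\times\gl_n(F)_U),\qquad G_U\simeq\mathfrak h(V)_U\times H,
\end{equation}
for the linear and the unitary side respectively. Fix compactly supported functions $\beta$ on $G$ and on $H$ with integral one. For $\varphi'\in\cS(\gl_n(F)_U,\cS(E_n))$ and $\varphi\in\cS(\mathfrak h(V)_U,\Omega)$, define test functions supported on $G_U$ by
\begin{align*}
(g\ff'_{\varphi'})(c(X))&=\int_{\GL_n(F)}\beta(h^{-1}g)\,R(h)\varphi'(h^{-1}Xh)\,dh,\\
((h_1,h_2)\ff_\varphi)(c(X))&=\beta(h_1^{-1}h_2)\,\omega_V(h_1)\varphi(h_1^{-1}Xh_1)\omega_V(h_1)^{-1}.
\end{align*}
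We identify $\varphi'$ and $\varphi$ with their transforms under $\dagger$ and $\ddagger$.

\begin{proposition}\label{prop:transfer}
Let $U$ carry a section.
\begin{enumerate}
\item The functions $\ff'_{\varphi'}$ and $(\ff_{\varphi^V})$ match if and only if $\varphi'$ and $(\varphi^V)$ do.
\item For each $\ff'$ that is Schwartz on $G_U$, there is a $\varphi'$ such that all invariant functionals agree on $\ff'$ and $\ff'_{\varphi'}$. The same holds on the unitary side.
\item Let $D$ be an invariant functional on $\cT'$ or on one $\cT^V$ whose restriction to $G_U$ is nonzero. Then $D$ is nonzero on a member of some matching pair.
\end{enumerate}
\end{proposition}
\begin{proof}
By construction, $O'(c_p,q)$ and $O(c_p,q)$ are the two sides of \eqref{eq:JR}. So (1) follows from Proposition~\ref{prop:indep}.

For (2), replace $\beta\otimes\varphi'$ in the definition by an arbitrary Schwartz function on $G\times\gl_n(F)_U$. By \eqref{eq:polar} this is integration along the fibers of a surjective submersion, so it is onto (see \cite[Appendix~B]{AG} for archimedean $F$). It carries right translation on the factor $G$ to the action on $\cT'$. Hence invariant functionals factor through integration over $G$. The unitary case is the same.

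For (3), by (2) there is a $\nu\in C_c^\infty(U)$ such that $\varphi\mapsto D(\ff_{\nu\varphi})$ is a nonzero continuous functional on the full Schwartz space. Apply Theorem~\ref{thm:JR}(1), multiply both sides by $\nu$, and use (1).
\end{proof}

The group $\GL_n(F)$ acts freely and properly on the triples conjugate to some $(\delta,1,q)$, and the same is true on the unitary side. We therefore also have the following.

\begin{lemma}\label{lem:prescribe}
Given a section near a separable $p_0$ and given $q_0$, any smooth function of $(p,q)$ with support sufficiently near $(p_0,q_0)$ equals $O'(c_p,q;\ff')$ for some matching pair. At a nonarchimedean split place this can be taken to be a regular split pair to which the $c_p$ are adapted.\qed
\end{lemma}

\subsection{Fundamental lemma}
The next result is Wang's \cite[\S4]{Wan}, now valid for all representatives. We recall her argument, which goes back to \cite[Lemma~8.8]{Kot}.

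\begin{proposition}\label{prop:FL}
Let $E/F$ be an unramified field extension of odd residue characteristic, with $\psi$ and $\mu$ unramified and $j$ a unit. Let $K=\GL_n(\cO_E)$, and give $K$ and $K\cap H$ volume one. Let $\phi_0\in\omega_{V^+}$ be the spherical unit vector. Then $1_K\otimes1_{\cO_{E,n}}$ matches the family equal to $1_K\otimes\phi_0\otimes\bar\phi_0$ on $V^+$ and to zero on the other space.
\end{proposition}
\begin{proof}
Both sides vanish unless $p\in\cO_F[t]$ and $p(0)$ is a unit. In that case the norm from $\cO_E[\delta]^\times$ to $\cO_F[\delta]^\times$ is surjective, by Lang's theorem and Hensel's lemma. By Proposition~\ref{prop:indep} we may take $c\in\cO_E[\delta]^\times$. Then $g^{-1}\delta g\in K$ if and only if $g^{-1}cg\in K$.

If $g^{-1}c\bar g\in K$, it follows that $g^{-1}\bar g\in K$, so $g\in\GL_n(F)K$. If $h_1^{-1}ch_2\in K$, it follows that $h_1^{-1}h_2\in K$. The transforms $1_{\cO_{E,n}}^\dagger$ and $(\phi_0\otimes\bar\phi_0)^\ddagger$ are the characteristic functions of the standard lattices. So the two orbital integrals are those of Theorem~\ref{thm:JR}(3).
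\end{proof}

\section{Comparison of relative trace formulas}
A \emph{good pair} is a pair $(\ff',\ff)$ of global test functions with the following properties. It matches at every place (jointly on a finite set of places where it need not factor). It is the unramified pair at almost all places. It is a regular split pair at some place $v_0$. Central translates of good pairs are good. By Propositions~\ref{prop:geoGL} and~\ref{prop:geoU},
\begin{equation}\label{eq:geo}
I(\ff')=J(\ff)\qquad\text{for every good pair.}
\end{equation}

\subsection{Spectral side of relative trace formulas}
For cuspidal $\pi$, define linear forms by
\begin{align*}
I_\pi(f\otimes\Phi)&=\sum_\varphi\int_{[G]}(\pi(f)\varphi)(g)\ol{\varphi(\bar g)}\sum_{z\in E_n}(R(g)\Phi)(z)\,dg,\\
J_\pi^V(f\otimes\phi_1\otimes\bar\phi_2)&=\sum_\varphi\cP_V(\pi(f)\varphi,\phi_1)\ol{\cP_V(\varphi,\phi_2)},
\end{align*}
where $\varphi$ runs over an orthonormal basis. Put $J_\pi(\ff)=\sum_VJ_\pi^V(\ff^V)$. For a good pair, Lemma~\ref{lem:regular}(2) with $W=0$ and $W=E_n$ shows that only functions with $\Phi(0)=\widehat\Phi(0)=0$ occur. The first integral therefore converges absolutely.

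Let $\chi$ be a unitary character of $[Z]$. Suppose that the test functions, acting by convolution, map $L^2([G],\chi)$ into its cuspidal subspace. The kernels are then sums over cuspidal representations. With a suitable measure on $[Z]$,
\begin{equation}\label{eq:spec}
\int_{[Z]}I(\ff'^a)\chi(a)\,da=\sum_\pi I_\pi(\ff'),\qquad\int_{[Z]}J(\ff^a)\chi(a)\,da=\sum_\pi J_\pi(\ff),
\end{equation}
where $\pi$ has central character $\chi$. Propositions~\ref{prop:geoGL} and~\ref{prop:geoU} justify the interchange of integrals, and the sums converge absolutely by \cite[Proposition~A.1.2]{BPcomp}.

\subsection{Multipliers}
Let $\Sigma$ be a finite set of places. A \emph{multiplier} at $\Sigma$ is a continuous operator $f\mapsto\mm\star f$ on $\cS(G(F_\Sigma))$ such that $\pi(\mm\star f)=\mm(\pi)\pi(f)$ for each irreducible $\pi$, where $\mm(\pi)$ is a scalar. It acts on $\cT'$ and on each $\cT^V$.

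\begin{proposition}\label{prop:mult}
If $\ff'_\Sigma$ and $\ff_\Sigma$ match, then so do $\mm\star\ff'_\Sigma$ and $\mm\star\ff_\Sigma$.
\end{proposition}
\begin{proof}
Choose a finite split place $v_1\notin\Sigma$. By Lemma~\ref{lem:vanish} and \eqref{eq:RS}, there is a split pair at $v_1$ that lies in a supercuspidal Bernstein component and has a nonzero orbital integral.

Any $\gamma\in G(F)$ for which $p_\gamma$ is separable and the first basis vector is cyclic under $\gamma\bar\gamma$ determines a representative $c$, which is a rational function of $\gamma$. So global triples $(p,c,q)$ are dense in the local triples over $\Sigma\cup\{v_1\}$. By continuity, it is enough to compare the orbital integrals of $\mm\star\ff'_\Sigma$ and $\mm\star\ff_\Sigma$ at a global triple at which the orbital integral at $v_1$ is nonzero. Fix such a triple.

At the remaining places, choose matching pairs whose orbital integrals at $(c,q)$ are nonzero. Use the unramified pair almost everywhere and Lemma~\ref{lem:prescribe} elsewhere. At one further split place $v_0$, take any of the regular pairs of that lemma, for a section through $c$. This gives a good pair $(\ff',\ff)$ that acts cuspidally.

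By \eqref{eq:geo} and \eqref{eq:spec}, $\sum_\pi I_\pi(\ff')=\sum_\pi J_\pi(\ff)$ for each central character. We may insert spherical Hecke operators at almost all split places. These separate cuspidal representations \cite[Corollary~B]{Ram}, so $I_\pi(\ff')=J_\pi(\ff)$ for every $\pi$, by linear independence of characters. Multiply by $\mm(\pi_\Sigma)$ and sum. The formulas \eqref{eq:spec} do not require matching, so Fourier inversion on $[Z]$ gives
\[I(\mm\star\ff')=J(\mm\star\ff).\]

Now shrink the support at $v_0$ to the polynomial $p$. By absolute convergence, $I_p(\mm\star\ff')=J_p(\mm\star\ff)$. Expand both sides using $c$, and shrink the support at $v_0$ to $q$. This gives equality of the global orbital integrals at $(c,q)$. Their factors outside $\Sigma$ are equal and nonzero.
\end{proof}

\subsection{Relative trace identity}
\begin{theorem}\label{thm:identity}
For every cuspidal $\pi$ and every good pair, $I_\pi(\ff')=J_\pi(\ff)$.
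\end{theorem}
\begin{proof}
Let $\chi$ be the central character of $\pi$. Fix a level $K$ under which $\ff'$ and the finitely many nonzero $\ff^V$ are bi-invariant. By the Jacquet--Shalika classification, $\pi$ is not nearly equivalent to a constituent of an Eisenstein series. So \cite[Theorems~1.1 and~3.6]{BPLZZ} provides a multiplier $\mm$ with $\mm(\pi)=1$ such that $\mm\star f$ maps $L^2([G],\chi)$ into $\pi$ for every bi-$K$-invariant $f$. It is built from archimedean multipliers and from spherical Hecke operators at finitely many unramified places, which we may take different from $v_0$. On spherical functions these operators act as elements of the Bernstein center do. By Proposition~\ref{prop:mult}, $(\mm\star\ff',\mm\star\ff)$ is a good pair. Apply \eqref{eq:geo} and \eqref{eq:spec} to it.
\end{proof}

\section{Local distributions}
This section is local.

\subsection{Multiplicity one}
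\begin{proposition}\label{prop:orbits}
Suppose that $F$ is nonarchimedean or that $G$ is a complex group. Let
\[\Pi=\Ind_P^G(\tau_1|\cdot|_E^{s_1}\otimes\dots\otimes\tau_r|\cdot|_E^{s_r}),\]
with $\tau_i$ tempered and $s_1\ge\dots\ge s_r$ real. An $H$-invariant functional on $\Pi\otimes\omega_V$ is determined by its restriction to sections supported on the open $H$-orbits of $P\bs G$.
\end{proposition}
\begin{proof}
\emph{Nonarchimedean case.} Write $\Pi=\Pi_1\times\Pi_2$ with $\Pi_1=\tau_1|\cdot|_E^{s_1}$, and let $P_1$ be the corresponding maximal parabolic subgroup. Consider the finitely many orbits of $H$ on the free submodules $X\subseteq V$ of the rank of $\Pi_1$. An open orbit has stabilizer $\U(X)\times\U(X^\perp)$, on which $\omega_V=\omega_X\otimes\omega_{X^\perp}$. By induction on $r$, it suffices to show that no other orbit carries a functional.

So let $X_0=X\cap X^\perp$ have rank $d>0$. The stabilizer $Q$ of $X$ contains the unipotent radical $N_0$ of the stabilizer of $X_0$. It also contains elements $a(t)$ acting by $t$, $1$, $\bar t^{-1}$ on $X_0$, $X_0^\perp/X_0$, $V/X_0^\perp$. The subgroup $Z_0\subseteq N_0$ fixing $X_0^\perp$ acts trivially on $\Pi_1\otimes\Pi_2$. In the mixed model $\cS(X_0^*,\omega_{X_0^\perp/X_0})$, taking $Z_0$-coinvariants means restricting to $\{x:x\otimes\bar x=0\}$.

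If $E$ is a field, this set is the origin. On the coinvariants $N_0$ acts trivially, and $a(t)$ acts by a character of absolute value $|t|_E^{d/2}$. The group $N_0$ maps onto the product of the unipotent radicals attached to $X_0\subseteq X$ and $X_0^\perp/X\subseteq V/X$. So a functional factors through the corresponding Jacquet modules of $\Pi_1$ and $\Pi_2$. At $a(t)$, the factor $\delta_{P_1}^{1/2}=|t|_E^{dn/2}$ and the normalization $|t|_E^{d(n-2d)/2}$ of the Jacquet modules together cancel $\delta_Q=|t|_E^{d(n-d)}$. Hence a functional can exist only if
\begin{equation}\label{eq:exp}
e_1-e_2+\tfrac12=0 .
\end{equation}
Here $|t|_E^{de_1}$ and $|t|_E^{de_2}$ are the absolute values of central characters of $\GL(X_0)$ and $\GL(V/X_0^\perp)$ in the normalized Jacquet modules. By Casselman's criterion and the geometric lemma, $e_1\ge s_1\ge e_2$. So \eqref{eq:exp} is impossible.

If $E$ is split, the set $x\otimes\bar x=0$ is the union of $x^+=0$ and $x^-=0$. The coinvariants then have a two-step filtration, each step living on one of these subspaces. On each step, repeat the computation with the corresponding component $X_0^\pm$ in place of $X_0$.

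\emph{Archimedean case.} We may assume that $P$ is a Borel subgroup and that the $\tau_i$ are characters. Each flag has an adapted basis $e_1,\dots,e_n$ in which $e_k$ pairs only with $e_{w(k)}$, for some permutation $w$. (For split $E$, this refers to $e_k^+$ and $e_{w(k)}^-$.) The orbit is open if and only if $w=1$. Suppose that $w\neq1$, and let $i$ be the first index moved by $w$.

By Bruhat's theory, a functional supported on this orbit gives a functional on the tensor product of the inducing character, a symmetric power of the conormal space, and $\omega_V$. This functional is invariant under the stabilizer, and the modulus characters cancel as before. The stabilizer contains the transvections along $e_i$, which act unipotently on the first two factors. So in the mixed model for $e_i$, the resulting functionals on $\omega_V$ are supported on $x\bar x=0$.

If $E$ is a field, let $a(t)$, for $t>0$, scale $e_i$ by $t$ and $e_{w(i)}$ by $t^{-1}$. It acts on the jets at $x=0$ with eigenvalues $t^m$, $m\geq1$. On the inducing character it acts by $t^{2(s_i-s_{w(i)})}$. The conormal space involves only roots $(k,l)$ with $k<l$ and $w(k)>w(l)$, and these have nonnegative weight by the minimality of $i$. The total exponent is positive, which contradicts invariance.

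If $E$ is split, use the cocharacter attached to $e_i^+$ on the open set $x^-\ne0$. It shows that the functionals are supported on $x^-=0$. Then use the cocharacter attached to $e_i^-$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:local}]
Let $m(\pi)$ denote the sum in the theorem. Every $\pi$ is a quotient of some $\Pi$ as above in which the $\tau_i$ are discrete series. As $V$ varies, the open orbits correspond to tuples $(V_1,\dots,V_r)$ of skew-Hermitian spaces and have stabilizers $\prod\U(V_i)$. Hence $m(\pi)\le\prod m(\tau_i)$. If $E=\C$, the $\tau_i$ are characters, and the dichotomy for $\U(1)$ finishes the proof.

Let $F$ be nonarchimedean. A discrete series representation is a quotient of $\varrho|\cdot|_E^a\times\varrho|\cdot|_E^{a+1}\times\cdots$ with $\varrho$ supercuspidal. The proof of Proposition~\ref{prop:orbits} applies to this representation too, since $e_1-e_2$ in \eqref{eq:exp} is now an integer. So we may assume that $\pi$ is unitary supercuspidal, with central character $\chi$.

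We claim that $M_V=(\pi\otimes\omega_V)_H$. Matrix coefficients make $\pi\otimes\bar\pi$ a direct summand of the space $C_c^\infty(G,\chi)$ of functions compactly supported modulo $Z$. Since $Z\cap H$ is compact, integration over $H$ is injective on $(C_c^\infty(G,\chi)\otimes\omega_V)_H$. For $x\in\pi\otimes\omega_V$ and $v\in\pi$, the integral of $x\otimes\bar v$ is a function on $G$ whose pairing with $\phi$ at $g$ is $\alpha(x,\pi(g)^{-1}v\otimes\phi)$. The claim follows.

Every element of $M_V\otimes\ol{M_{V'}}$ has the form $[\ff]$. So Lemma~\ref{lem:vanish} shows that $M_V\ne0$ for at most one $V$. It remains to bound the dimension.

Let $\mathsf s$ be an antilinear involution of $V$ with $\langle\mathsf sz,\mathsf sw\rangle=\langle w,z\rangle$, and put $g^\flat=\mathsf sg^*\mathsf s$. There is an antiunitary operator $\mathsf s_\omega$ on $\omega_V$ that conjugates $\rho(z)$ to $\rho(\mathsf sz)$ and, by \eqref{eq:weyl}, $\omega_V(h)$ to $\omega_V(\mathsf sh\mathsf s)$. Put $A^\flat=\mathsf s_\omega A^*\mathsf s_\omega^{-1}$, so that $(A^\flat)^\ddagger(z)=A^\ddagger(\mathsf sz)$. Put $\ff^\flat(g)=\ff(g^\flat)^\flat$. Another choice of $\mathsf s$ changes $\ff^\flat$ by the action of $H\times H$. On $V_q$ we may therefore take $\mathsf s$ to be the conjugation of $L_E$, for which $c^\flat=c$ and $\mathsf s1=1$. Hence $\ff^\flat$ and $\ff$ have the same orbital integrals, and $[\ff^\flat]=[\ff]$ by Lemma~\ref{lem:vanish}.

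By the theorem of Gelfand and Kazhdan, some antiunitary operator conjugates $\pi(g)$ to $\pi(g^\flat)^{-1}$. Together with $\mathsf s_\omega$ it induces an antilinear bijection $x\mapsto x^{\mathsf s}$ of $M_V$. The equality $[\ff^\flat]=[\ff]$ reads $x\otimes\bar y=y^{\mathsf s}\otimes\ol{x^{\mathsf s}}$ for all $x,y\in M_V$. This forces $\dim M_V\le1$.
\end{proof}

\subsection{Nonvanishing results}
Let $\pi$ be generic and unitary. Let $N$ be the upper triangular unipotent group, with the character $\psi_N(u)=\psi_E(\sum u_{i,i+1})$. Give the Whittaker model of $\pi$ the inner product $\int_{N_{n-1}(E)\bs\GL_{n-1}(E)}W\ol{W'}$. Let
\[
\lambda(s,W,W',\Phi)=\int_{N(E)\bs G}W(g)W'(g)\Phi(e_ng)\mu(g)|g|_E^s\,dg
\]
be the Rankin--Selberg integral for $\pi\times\sig{\pi^\vee}$, where $e_n=(0,\dots,0,1)$. The value $\lambda^\natural$ of $\lambda/L(s)$ at $\frac12$ is a nonzero invariant functional \cite{JPSS,Jac}. Put
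\[
I^\natural_\pi(f\otimes\Phi)=\sum_W\lambda^\natural(\pi(f)W,\sig{\ol W},\Phi),\qquad\sig{\ol W}(g)=\ol{W(\bar g)},
\]
where $W$ runs over an orthonormal basis. For tempered $\pi$ put $I_\pi=L(\frac12)I_\pi^\natural$.

For a nonzero $H$-invariant functional $\ell$ on $\pi\otimes\omega_V$, put
\[J_\ell(f\otimes\phi_1\otimes\bar\phi_2)=\sum_e\ell(\pi(f)e,\phi_1)\ol{\ell(e,\phi_2)},\]
again over an orthonormal basis. For tempered $\pi$, define $J_\pi^V$ in the same way with $\alpha$ in place of $\ell\otimes\bar\ell$. At split places $I_\pi^\natural$ and $J_\ell$ are proportional under \eqref{eq:split}, by multiplicity one.

\begin{lemma}\label{lem:nonU}
There is a matching pair with $J_\ell(\ff^V)\ne0$.
\end{lemma}
\begin{proof}
We have $J_\ell(f*f^*\otimes\phi\otimes\bar\phi)=\sum_e|\ell(\pi(f)e,\phi)|^2$. This is positive for some $\phi$ and some $f$ with support arbitrarily near $1$. Apply Proposition~\ref{prop:transfer}(3) to the section $\sqrt t$.
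\end{proof}

\begin{proposition}\label{prop:nonGL}
If $E$ is a field, there is a matching pair with $I_\pi^\natural(\ff')\neq0$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:transfer}(3), it suffices to show that $I_\pi^\natural$ is nonzero on the regular semisimple set.

Suppose first that $\pi$ is tempered. We argue as in the appendix by Ichino and Zhang to \cite{Zha14}. By \eqref{eq:RS} over the base field $E$, for suitable $v$, $w$ and $\Phi'$ the form $I_\pi(f\otimes\Phi)$ is a nonzero multiple of
\[
\int_G\int_Gf(\gamma)\langle\pi(g\gamma\bar g^{-1})w,v\rangle\langle R(g)\Phi,\Phi'\rangle\,d\gamma\,dg .
\]
This converges absolutely by \eqref{eq:Xi}. So $I_\pi(\cdot\otimes\Phi)$ is a locally integrable function, and the assertion follows.

In general $\pi=\Ind_P^G\tau$, where $P=MN_P$ and $\tau=\bigotimes\tau_i|\cdot|_E^{s_i}$ with $\tau_i$ tempered and $s_1>\dots>s_r$. Realize $\pi^\vee$ as $\Ind_{P^-}^G\tau^\vee$. Proposition~\ref{prop:orbits}, applied to the algebra $E\times E$ over $E$, shows that $\lambda^\natural$ is nonzero on the open orbit $M\bs G$ of $P\bs G\times P^-\bs G$. By multiplicity one, on that orbit it is a nonzero multiple of
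\begin{equation}\label{eq:open}
\int_{M\bs G}\lambda_M\big(\varphi(g),\varphi'(g),R(g)\Phi\big)\,dg,
\end{equation}
where $\lambda_M$ is the product of the Rankin--Selberg functionals of the $\tau_i$. By the tempered case we can choose $\Phi$, and a point $\gamma_M\in M$ with regular semisimple blocks, such that $\gamma_M$ lies in the support of $I_\tau(\cdot\otimes\Phi)$.

Let $a=\diag(a_1 1,\dots,a_r1)$, with $a_i\in F^\times$, tend to infinity in the positive chamber. Let $\xi(a)$ be $\delta_P(a)^{-1/2}$ times the central character of $\tau$ at $a$. By Langlands' lemma \cite[IV.4, XI.2]{BW}, $\xi(a)^{-1}\langle\pi(a)v,w\rangle$ tends to a nonzero constant times $\langle v(1),w(1)\rangle$. Here $v(1)$ and $w(1)$ are computed in the models $\pi\simeq\Ind_{P^-}^G\tau$ and $\pi^\vee\simeq\Ind_P^G\tau^\vee$. The transposes of these evaluation maps are Dirac sections at the base points of the models fixed above.

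Take $f_1$ supported near $\gamma_M$ and $f_2$ supported near $1$, both of product form in the coordinates $N_P^-MN_P$. Let $\mathrm d_a$ be the Dirac mass at $a$. Using the Banach--Steinhaus theorem if $F=\R$, we get
\[
\xi(a)^{-1}I_\pi^\natural\big((f_1*\mathrm d_a*f_2)\otimes\Phi\big)\longrightarrow\lambda^\natural(\sig{\mathcal K},\Phi).
\]
Here $\sigma$ acts on the second factor, and $\mathcal K\in\pi\otimes\pi^\vee$ is the smoothed pair of Dirac sections. In the big-cell coordinates $(n^-,n)$ it has the form
\[\mathcal K(n^-,n)=\beta_1(n^-)\beta_2(n)\,\tau(f_M)\tau(f'_M).\]
The functions $\beta_1,\beta_2,f_M'$ are arbitrary with support near $1$, and $f_M$ is arbitrary with support near $\gamma_M$. As $\beta_1,\beta_2,f_M'$ approach Dirac masses, \eqref{eq:open} tends to a nonzero multiple of $I_\tau(f_M\otimes\Phi)$. So the limit is nonzero for a suitable choice.

It remains to see that the support of $f_1*\mathrm d_a*f_2$ is regular semisimple when $a$ is large. Each of its elements is $\sigma$-conjugate to some $\gamma=au$ with $u=n^-mn$ near $\gamma_M$. Since $aua=(an^-a^{-1})a^2m(a^{-1}na)$, the element $\gamma\bar\gamma$ is conjugate to $a^2u'$ with $u'$ near $\gamma_M\bar\gamma_M$. Put $t=a_i^2x$ in $\det(u'-ta^{-2})$ and divide by the large factors coming from the blocks after the $i$th. For $x$ in a compact set not containing $0$, the result is close to a nonzero multiple of the characteristic polynomial of the $i$th block of $\gamma_M\bar\gamma_M$. So each block contributes its full number of simple roots, of size comparable to $|a_i|^2$. Hence $p_\gamma$ is separable.
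\end{proof}

\begin{lemma}\label{lem:v0}
At a nonarchimedean split place, suppose that $\pi$ is unramified and that $\ell(e,\phi)\ne0$ for a spherical vector $e$ and some $\phi$. Then some regular split pair has $J_\ell(\ff)\ne0$ and $I^\natural_\pi(\ff')\ne0$.
\end{lemma}
\begin{proof}
Write $\pi=\pi_1\boxtimes\pi_2$. Let $\mathcal I$ be the standard Iwahori subgroup, with idempotent $e_{\mathcal I}$, and let $a=\diag(\varpi^{n-1},\dots,\varpi,1)$. The Hecke operator $T_a=e_{\mathcal I}*\mathrm d_a*e_{\mathcal I}$ is invertible on $\pi_1^{\mathcal I}$, and $T_a^k=T_{a^k}$. By the Cayley--Hamilton theorem, some $f_1=\sum_{k\ge1}c_kT_{a^k}$ acts on $\pi_1$ as $e_{\mathcal I}$. For $\ff'=f_1\otimes e_{\mathcal I}\otimes\phi\otimes\bar\phi$, the value $J_\ell(\ff)$ is then a positive multiple of a sum of squares that includes $|\ell(e,\phi)|^2$. Elements of $\mathcal Ia^k\mathcal I$ have eigenvalues in $F$ with distinct absolute values. So $D=I_\pi^\natural$ is nonzero on the set where $p_\gamma$ has $n$ distinct roots in $F$.

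Let $T$ be the diagonal torus of $\GL_n(F)$, so that $L=F^n$. The map $(g,d)\mapsto g^{-1}(d,1)\bar g$ on $G\times T_{\mathrm{reg}}$ is a submersion onto this set. As in Proposition~\ref{prop:transfer}(2), $D$ is nonzero on the image of some $\beta\otimes\beta_0\otimes\Phi$, where $\beta_0$ has small support in $T_{\mathrm{reg}}$. As a function of $\Phi$, this value is a nonzero $T$-invariant functional $D_1$ on $\cS(L_E)$. Let $\cS^{\mathrm{reg}}$ be the space of $\Phi$ with $\Phi^\dagger$ supported in $L^\times\times L^\times$. If $\Phi\in R(e')\cS^{\mathrm{reg}}$ for some $e'\in L_E^\times$, then the image of $\beta\otimes\beta_0\otimes\Phi$ is regular, by \eqref{eq:change}.

It therefore suffices to show that the spaces $R(e')\cS^{\mathrm{reg}}$ span the $T$-coinvariants of $\cS(L_E)$. This statement is a tensor product over the factors of $L$, so let $L=F$. A functional that kills $\cS^{\mathrm{reg}}$ is supported on $xy=0$ after applying $\dagger$. It is thus invariant under multiplication by $\psi(bxy)$ for all $b$, that is, under a maximal unipotent subgroup of $\SL_2(F)$ acting on $E=F^2$. A functional that kills every $R(e')\cS^{\mathrm{reg}}$ is invariant under two different such subgroups, and hence under $\SL_2(F)$. It is then a combination of the Dirac mass at $0$ and Haar measure. The group $T$ acts on these by two distinct nontrivial characters, so no nonzero combination is $T$-invariant.
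\end{proof}

\subsection{Local distribution identity}
\begin{theorem}\label{thm:localid}
Let $\pi$ be tempered. For every matching pair if $E$ is a field, and for every split pair otherwise,
\[I_\pi(\ff')=\sum_V\kappa_VJ_\pi^V(\ff^V).\]
The constants $\kappa_V\ne0$ do not depend on $\pi$. They equal $1$ for unramified data at odd places where $j$ is a unit, and $\prod_v\kappa_{V_v}=1$ for every global $V$.
\end{theorem}
\begin{proof}
We first prove the identity after integration against the Plancherel measure $d\pi$. We use the Plancherel formula and its Whittaker form \cite[\S2]{BPpl},
\[
\int\sum_W(\pi(f)W)(x)\ol{W(y)}\,d\pi=\int_{N(E)}f(x^{-1}uy)\psi_N(u)\,du .
\]
The estimates in that reference and \eqref{eq:Xi} show that $I_\pi(\ff')$ and $J_\pi^V(\ff^V)$ are continuous and integrable in $\pi$. They give
\begin{align*}
D'(\ff')&:=\int I_\pi(\ff')\,d\pi=\int_{N(E)\bs G}\int_{N(E)}(g\ff')(u)(e_n)\psi_N(u)\,du\,dg,\\
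D^V(\ff^V)&:=\int J^V_\pi(\ff^V)\,d\pi=\int_H\tr\big(((1,h)\ff^V)(1)\big)\,dh .
\end{align*}
Both functionals are supported over $p=(t-1)^n$. After multiplying by a cutoff in $p$, Proposition~\ref{prop:transfer} lets us assume that $\ff'=\ff'_{\varphi'}$ and $\ff^V=\ff_{\varphi^V}$, for the section $\sqrt t$ and matching $\varphi'$ and $\varphi^V$. Let $\widehat\varphi$ denote the Fourier transform of $X\mapsto\varphi(1+X)$. By \eqref{eq:weyl} with $X=0$,
\begin{equation}\label{eq:DV}
D^V(\ff^V)=\tr\varphi^V(1)\doteq\int_{\mathfrak h(V)\times V}\widehat\varphi^V(Y,z)\,dY\,dz .
\end{equation}

Every $u\in N(E)$ can be written as $v^{-1}\sqrt{1+X}\,\bar v$, with $v\in N(E)$ and $X\in\mathfrak n(F)$. The pair $(v,X)$ is unique up to $N(F)$, and the Jacobian is $\doteq1$. Moreover $\psi_N(u)=\psi(\frac12\sum X_{i,i+1})=\psi(\tr XY_0)$, where $Y_0$ has entries $\frac12$ on the subdiagonal and zero elsewhere. Hence
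\begin{align*}
D'(\ff')&\doteq\int_{N(F)\bs\GL_n(F)}\int_{\mathfrak n}\int_{F^n}\varphi'(1+h^{-1}Xh,e_nh,y)\psi(\tr XY_0)\eta(h)|h|\,dy\,dX\,dh\\
&=\int_{N(F)\bs\GL_n(F)}\int_{Y_0+\mathfrak b}\int_{F^n}\widehat\varphi'(h^{-1}Yh,e_nh,y)\eta(h)|h|\,dy\,dY\,dh,
\end{align*}
where $\mathfrak b$ is the space of upper triangular matrices. The map $(Y,h)\mapsto(h^{-1}Yh,e_nh)$ identifies $(Y_0+\mathfrak b)\times^{N}\GL_n$ with the set of pairs $(Y,x)$ such that $x$ is cyclic for $Y$. Its Jacobian is $\doteq|h|$. So the last integral converges absolutely, which also justifies the preceding rearrangement. We obtain
\begin{equation}\label{eq:D'}
D'(\ff')\doteq\eta(b)\int\widehat\varphi'(Y,x,y)\,\eta\big(\det(x,xY,\dots,xY^{n-1})\big)\,dY\,dx\,dy,
\end{equation}
where $b$ is a signed power of $2$ depending only on $n$.

In the coordinates $(h,p,q)$ of \eqref{eq:JR} we have $dY\,dx\,dy=dh\,dp\,dq$. Indeed, the Jacobian is a unit on $\GL_n\times\mathbf A^{2n}$ defined over $\mathbb Z$, and it is invariant in $h$. The unitary coordinates become the same ones over $E$, so there $dY\,dz\doteq dh\,dp\,dq$. Thus \eqref{eq:D'} and \eqref{eq:DV} are the integrals over $(p,q)$ of the orbital integrals of $\widehat\varphi'$ and $\widehat\varphi^V$. Theorem~\ref{thm:JR}(2) now gives
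\begin{equation}\label{eq:integrated}
D'(\ff')=\sum_V\kappa_VD^V(\ff^V),\qquad\kappa_V\doteq\eta(b)\epsilon_V .
\end{equation}
These constants have the stated properties.

Suppose that $E$ is split. Expanding \eqref{eq:RS} shows that $I_\pi(\ff')=\kappa'J^V_\pi(\ff)$ with $\kappa'$ independent of $\pi$, as in \cite[\S6]{Wan}. Then \eqref{eq:integrated} gives $\kappa'=\kappa_V$.

Suppose that $E$ is a field. By Proposition~\ref{prop:mult} and \eqref{eq:integrated},
\[
\int\mm(\pi)\Big(I_\pi(\ff')-\sum_V\kappa_VJ_\pi^V(\ff^V)\Big)d\pi=0
\]
for every multiplier $\mm$. By continuity in $\pi$, it suffices to have enough multipliers to apply the Stone--Weierstrass theorem. If $F$ is nonarchimedean, the integrand has compact support. The Bernstein center separates the tempered representations of $\GL_n(E)$, and its restriction to them is stable under complex conjugation.

If $E=\C$, tempered representations are separated by their infinitesimal characters $(\lambda_1,\lambda_2)\in\C^n\times\C^n$. By \cite[Theorem~2.13]{BPLZZ}, an $S_n\times S_n$-invariant entire function is a multiplier if it decays rapidly within every bounded distance of the real subspaces $i\R^n\times i\R^n$ and $\{\lambda_2=\pm w\bar\lambda_1\}$, $w\in S_n$. Let $\mathsf p_k$ be the $k$th power sum, and put
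\[\mathsf P=\sum_{k=1}^n\sum_\pm\big(\mathsf p_k(\lambda_1)\pm\mathsf p_k(\lambda_2)\big)^{4\cdot n!/k}.\]
On each of these subspaces every bracket is real or purely imaginary. So the homogeneous polynomial $\mathsf P$ is positive there away from $0$. Hence $\mathsf Qe^{-m\mathsf P}$ is a multiplier for every invariant polynomial $\mathsf Q$ and every $m\ge1$. These functions span a dense subalgebra of the continuous functions on the tempered dual that vanish at infinity.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:local}]
Let $\pi$ be tempered. By Proposition~\ref{prop:nonGL} and Theorem~\ref{thm:localid}, $J_\pi^V\ne0$ for some $V$. So $\alpha\neq0$ for this $V$, and $m(\pi)=1$.
\end{proof}

In particular, for tempered $\pi$ at any place, $\alpha\ne0$ if and only if $\Hom_H(\pi\otimes\omega_V,\C)\ne0$.

\section{Proof of main results}
Let $S$ be large, and let $(\ff',\ff)$ be a factorizable good pair that is unramified outside $S$. Unfolding the Rankin--Selberg integral and the Petersson product \cite{JPSS} gives
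\begin{equation}\label{eq:factor}
I_\pi(\ff')=\frac{L(\frac12)}{\Res_{s=1}L^S(s,\pi\times\pi^\vee)}\prod_{v\in S}I^\natural_{\pi_v}(\ff'_v).
\end{equation}
The right side depends linearly on $\ff'$, and it is applied only to combinations of functions with $\Phi(0)=\widehat\Phi(0)=0$.

\subsection{Proof of Theorem~\ref{thm:main}}
By Theorem~\ref{thm:local} and the Hasse principle for skew-Hermitian spaces, at most one $V$ satisfies condition (1). If $\cP_V\ne0$, then $V$ satisfies (1). It therefore suffices to show that $L(\frac12)\ne0$ if and only if $\cP_V\neq0$ for some $V$.

Suppose that $\cP_V\ne0$. Choose $S$ so that $\cP_V$ is nonzero on vectors that are spherical outside $S$. Then enlarge $S$ by one split place $v_0$. By local multiplicity one, $\cP_V$ is a product $\prod_{v\in S}\ell_v$ on such vectors, and $\ell_{v_0}$ is nonzero on a spherical vector. Choose matching pairs with $J_{\ell_v}(\ff_v^{V})\ne0$, using Lemma~\ref{lem:v0} at $v_0$ and Lemma~\ref{lem:nonU} at the other places of $S$. Outside $S$ use the unramified pairs of Proposition~\ref{prop:FL} and their split analogues. The result is a good pair. No other space has a nonzero period, so $J_\pi(\ff)=J_\pi^V(\ff^V)\ne0$. By Theorem~\ref{thm:identity} and \eqref{eq:factor}, $L(\frac12)\ne0$.

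Conversely, suppose that $L(\frac12)\ne0$. Choose $S$ to contain a split place $v_0$ at which all data are unramified, so that the Rankin--Selberg functional there is nonzero on spherical vectors. For $v\in S$ choose matching pairs with $I_{\pi_v}^\natural(\ff'_v)\ne0$. Use Lemma~\ref{lem:v0} at $v_0$, split pairs at the other split places, and Proposition~\ref{prop:nonGL} at the rest. By \eqref{eq:factor} and Theorem~\ref{thm:identity}, $J_\pi(\ff)\ne0$. Hence $\cP_V\ne0$ for some $V$.\qed

\subsection{Proof of Theorem~\ref{thm:refined}}
(1) Choose $j$ to be a unit at $v$, and use the self-dual normalization of measures. Let $K=\GL_n(\cO_{E_v})$ and $K_H=K\cap H$. Then
\[\Vol(K)=\prod_{i=1}^n\zeta_{E_v}(i)^{-1},\qquad\Vol(K_H)=\prod_{i=1}^nL(i,\eta_v^i)^{-1}.\]
The unramified test functions match after division by $\Vol(K)$ and $\Vol(K_H)^2$ respectively. Theorem~\ref{thm:localid} and the unramified Rankin--Selberg formulas give
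\[
\frac{L_v(\frac12)}{L(1,\pi_v\times\pi_v^\vee)}=\frac{\Vol(K)}{\Vol(K_H)^2}\,\alpha_v(\varphi_v,\phi_v).
\]
This is the assertion.

(2) If $V$ fails condition (1) of Theorem~\ref{thm:main}, both sides vanish. Assume that it satisfies this condition, so that every $\alpha_v$ is nonzero. Choose $S$ so large that all data, including $\varphi$ and $\phi$, are unramified outside $S$, and so that $S$ contains a place $v_0$ as above. Use the measures attached to $S$. By multiplicity one there is a constant $C$ such that
\[
\frac{|\cP_V(\varphi,\phi)|^2}{\langle\varphi,\varphi\rangle}=C\prod_{v\in S}\frac{\alpha_v(\varphi_v,\phi_v)}{\langle\varphi_v,\varphi_v\rangle}
\]
for all vectors that are spherical unit vectors outside $S$. Hence $J_\pi^V(\ff^V)=C\prod_{v\in S}J^V_{\pi_v}(\ff^V_v)$.

Choose a good pair for which this product is nonzero. This is possible by Lemmas~\ref{lem:nonU} and~\ref{lem:v0}, with split pairs at the split places. Only $V$ contributes to Theorem~\ref{thm:identity}, and only $V_v$ contributes to Theorem~\ref{thm:localid}. Since $\prod_{v\in S}\kappa_{V_v}=1$, formula \eqref{eq:factor} gives
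\[C=\frac{L^S(\frac12)}{\Res_{s=1}L^S(s,\pi\times\pi^\vee)}.\]

The Tamagawa measures are obtained from ours by dividing by
\[\Delta_H^S=\prod_{i=1}^nL^S(i,\eta^i)\quad\text{and}\quad\Delta_G^S=\Res_{s=1}\zeta_E^S(s)\prod_{i=2}^n\zeta_E^S(i).\]
With these measures, $C$ is replaced by $C\Delta_G^S(\Delta_H^S)^{-2}=\cL^S(\frac12,\pi)/\Delta_H^S$. The factor $1/\Delta_H^S$ converts our local measures on $H$ into a factorization of the Tamagawa measure. By part (1), $\alpha_v^\natural=1$ on the spherical unit vectors for $v\notin S$. This is the required formula.\qed

\end{document}
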